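\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\w}{\omega}
\newcommand{\ww}{{{}^{\w}\w}}
\newcommand{\sbst}{\subseteq}
\newcommand{\as}{\subseteq^*}
\newcommand{\sm}{\setminus}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\mcf}{\mathfrak{mcf}}
\newcommand{\Dfin}{\mathfrak{D}_\mathrm{fin}}
\newcommand{\cov}{\mathsf{cov}}
\newcommand{\add}{\mathsf{add}}
\newcommand{\cof}{\mathsf{cof}}
\newcommand{\cf}{\mathsf{cf}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
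\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}

\title[Near coherence and $P_{\aleph_2}$-points]
{Near coherence of filters excludes $P_{\aleph_2}$-points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove in ZFC that the principle of near coherence of filters (NCF)
implies that there are no $P_{\aleph_2}$-points. It follows that NCF
implies $\fb=\aleph_1$ whenever $\fu<\fb^{+\w_1}$, for example when
$\fb=\fu$ or $\fc\le\aleph_{\w_1}$. Likewise, if $\aleph_1<\fb$ and
$\fr<\fb^{+\w_1}$, then some ultrapower $\ww/\cU$ has cofinality at most
$\fr$, and $\fr$ many families which are not finitely dominating cover
the Baire space. The proofs use a single filter, defined from
Todorcevic's function $\rho$: every $P_{\aleph_2}$-point nearly coherent
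with it has a selective finite-to-one image.
\end{abstract}

\maketitle

\section{Introduction}

Our notation for cardinal characteristics is that of \cite{BlassHBK}.
All filters are proper filters on $\w$ containing the cofinite sets.
For a finite-to-one $g\in\ww$ and a filter $\cF$, let
$g(\cF)=\{X : g^{-1}[X]\in\cF\}$. Filters $\cF$ and $\cG$ are
\emph{nearly coherent} if $g(\cF)\cup g(\cG)$ is contained in a filter
for some finite-to-one $g$. The principle NCF says that any two filters,
equivalently any two ultrafilters, are nearly coherent \cite{NCF1}.
An ultrafilter $\cU$ is a \emph{$P_\kappa$-point} if any fewer than
$\kappa$ of its members have a pseudo-intersection in $\cU$.

Call $Y\sbst\ww$ \emph{finitely dominating} if the pointwise maxima of
its finite subsets form a dominating family. Let $\cov(\Dfin)$ be the
least number of sets without this property needed to cover $\ww$, and put
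$$\mcf=\min\{\cof(\ww/\cU) : \cU\mbox{ is an ultrafilter}\}.$$
By \cite{ShTb}, $\max\{\fb,\fg\}\le\cov(\Dfin)\le\mcf$. Mildenberger,
Shelah and Tsaban \cite{MST} showed that the first inequality can be
strict, and Mildenberger and Shelah \cite{MSmcf} that $\mcf$ can exceed
$\fb^+$. Raising $\mcf$ above $\fu$ is a different matter, since
$\fu<\mcf$ is equivalent to NCF (see \cite{NCF1} and
Lemma~\ref{cofinal} below).

The standard models of NCF \cite{BlSh,NCF3,MSncf} all satisfy
$\fb=\fu=\aleph_1$, and the question is whether NCF can hold higher up.
NCF implies $\fu<\fd$, and this inequality can hold higher up: Blass and
Shelah \cite{BlShSmall} forced $\fu=\kappa<\fd=\lambda$, with a
$P_\kappa$-point, for arbitrary regular uncountable $\kappa<\lambda$.
Canjar showed that NCF fails in those particular models, and Mildenberger
that they have infinitely many near-coherence classes; see
\cite{MildClasses} for both. Two obstructions valid in all models can be
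read from the literature. By a result of Nyikos
\cite[Proposition 5]{BlMi}, NCF excludes $P_{\fb^+}$-points. Also,
Raisonnier's construction \cite{Rais} gives a rapid filter, and thus
refutes NCF, when $\add(\mathcal N)>\aleph_1$. Neither rules out an
analogue of the standard models with $\fb=\fu=\aleph_2$. We show that
there is no such analogue, at $\aleph_2$ or at any larger cardinal.

\begin{thm}\label{main}
Assume NCF. Then:
\begin{enumerate}
\item There are no $P_{\aleph_2}$-points.
\item If $\fu<\fb^{+\w_1}$, then $\fb=\aleph_1$.
\end{enumerate}
\end{thm}

Here $\fb^{+\w_1}$ is the $\w_1$-th cardinal after $\fb$. Under NCF the
hypothesis of (2) holds if $\fb=\fu$, and also if $\fc\le\aleph_{\w_1}$.
Its conclusion fixes $\mathfrak p$, $\mathfrak t$, $\mathfrak h$ and
$\add(\mathcal M)$ at $\aleph_1$ as well. We have not been able to remove
this hypothesis; Theorem~\ref{stronger} describes the case that remains.
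Part (1) has no extra hypothesis.

By the equivalences in \cite{NCF2}, the inequalities $\aleph_1<\fb$ and
$\fu<\fb^{+\w_1}$ now imply that the Stone--\v Cech remainder of the
half-line has more than one composant, and that the ideal of compact
operators on $\ell^2$ is a sum of two strictly smaller ideals. For the
cardinals studied in \cite{MST} we obtain an upper bound.

\begin{cor}\label{upper}
If $\aleph_1<\fb$ and $\fr<\fb^{+\w_1}$, then
$\cov(\Dfin)\le\mcf\le\fr$. In particular, if $\aleph_1<\fb=\fr$, then
$\max\{\fb,\fg\}=\cov(\Dfin)=\mcf=\fb$.
\end{cor}

The assumption $\aleph_1<\fb$ is needed: in Miller's model
$\fr=\aleph_1$ and $\fg=\cov(\Dfin)=\aleph_2$ \cite[\S11]{BlassHBK}.
Both results come from the following theorem.

\begin{thm}\label{filter}
There is a filter $\cF_\rho$ such that every $P_{\aleph_2}$-point nearly
coherent with $\cF_\rho$ has a selective finite-to-one image.
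\end{thm}

The filter is defined from Todorcevic's function $\rho$ \cite{Tod87}, in
the manner of Raisonnier's filter \cite{Rais} and of the filter which
Todorcevic attaches to a coherent tree \cite{Tod07}. The new ingredient
is a sequence of $\aleph_1$ two-colorings of $\w$, built in
Section~\ref{sep}. Any two of them are homogeneous together only on sets
which have a large gap at a place determined by $\rho$. A
$P_{\aleph_2}$-point contains one set which is almost homogeneous for all
of them, and this restricts the values of $\rho$.

\section{Making intervals long for an ultrafilter}

We write $\chi(\cU)$ for the least size of a base of $\cU$. For an
infinite $A\sbst\w$, let $A^+(n)$ be the least element of $A$ above $n$.
An ultrafilter is a \emph{Q-point} if, for each partition of $\w$ into
finite sets, it has a member meeting each piece at most once. It is
\emph{selective} if it is both a P-point (that is, a
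$P_{\aleph_1}$-point) and a Q-point.

Finite-to-one images of $P_\kappa$-points are $P_\kappa$-points, and
$\chi(g(\cU))\le\chi(\cU)$. We use the following standard facts; see
\cite{NCF1} and \cite[\S9]{BlassHBK}.

\begin{lem}\label{facts}
\mbox{}
\begin{enumerate}
\item If $\chi(\cU)<\fd$, then $\cU$ is a P-point (Ketonen) and has no
selective finite-to-one image.
\item NCF implies that $\fu<\fd$ and that there are no selective
ultrafilters.
\end{enumerate}
\end{lem}

The other lemmas of this section are also familiar in substance
(compare \cite{NCF1,BlMi}). We prove them in the forms we need.

\begin{lem}\label{long}
Assume that no finite-to-one image of the ultrafilter $\cU$ is a Q-point.
Then for each $a\in\ww$ there is $b\in\ww$ such that for all $A\in\cU$,
$$\{n : A\cap[a(n),b(n))\ne\emptyset\}\in\cU.$$
\end{lem}
\begin{proof}
Choose $0=k_0<k_1<\cdots$ such that $a(n)<k_{i+2}$ whenever $n<k_{i+1}$,
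and let $\pi$ take the value $i$ on $[k_i,k_{i+1})$. As $\pi(\cU)$ is not
a Q-point, there is a partition of $\w$ into finite sets such that each
member of $\pi(\cU)$ has two points in one piece. Let $h(i)$ be the
maximum of the piece containing $i$, and put $b(n)=k_{h(\pi(n))+1}$.

Suppose that $A\in\cU$ and that
$C=\{n : A\cap[a(n),b(n))=\emptyset\}$ is in $\cU$. Take
$E\sbst A\cap C$ in $\cU$ on which $\pi$ has constant parity. Since
$\pi[E]\in\pi(\cU)$, there are $n,n'\in E$ with
$\pi(n)<\pi(n')\le h(\pi(n))$. Then $\pi(n)+2\le\pi(n')$, so
$$a(n)<k_{\pi(n)+2}\le n'<k_{\pi(n')+1}\le b(n).$$
This is impossible, because $n'\in A$ and $n\in C$.
\end{proof}

Only Lemma~\ref{long} is needed for Theorem~\ref{filter}. The next three
lemmas are used in Section~\ref{small}.

\begin{lem}\label{bounded}
If $\chi(\cU)<\fd$, then each family of fewer than $\fd$ functions is
bounded in $\ww/\cU$.
\end{lem}
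\begin{proof}
Let $\cB$ be a base of $\cU$ of size less than $\fd$. There are fewer
than $\fd$ functions $f\circ A^+$ with $f$ in the family and $A\in\cB$.
Take an increasing $h$ dominated by none of them. If $h\le_\cU f$, then
$h\le f$ on some $A\in\cB$, and $h(n)\le h(A^+(n))\le f(A^+(n))$ for all
$n$. Thus $f<_\cU h$ for each $f$ in the family.
\end{proof}

\begin{lem}\label{fold}
For each ultrafilter $\cU$ and each $h\in\ww$ there are a finite-to-one
$\pi\in\ww$ and $E\in\cU$ such that $\pi(n')=\pi(n)$ whenever $n\in E$
and $n\le n'\le h(n)$.
\end{lem}
\begin{proof}
Choose $0=k_0<k_1<\cdots$ such that $h(n)<k_{i+2}$ whenever $n<k_{i+1}$.
For some $\ell\in\{0,1\}$, the set
$E=\bigcup_i[k_{2i+\ell},k_{2i+\ell+1})$ is in $\cU$. Let $\pi$ be $0$
below $k_\ell$, and $i$ on $[k_{2i+\ell},k_{2i+\ell+2})$.
\end{proof}

\begin{lem}\label{cofinal}
If the ultrafilters $\cU$ and $\cW$ are not nearly coherent, then
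$\cof(\ww/\cW)\le\chi(\cU)$.
\end{lem}
\begin{proof}
Let $\cB$ be a base of $\cU$. If $\{A^+ : A\in\cB\}$ is not cofinal in
$\ww/\cW$, it has an upper bound $h$ there. Apply Lemma~\ref{fold} to
$\cW$ and $h$. Given $X\in\cW$ and $A\in\cB$, there is $n\in X\cap E$
with $A^+(n)\le h(n)$, and then $\pi(n)\in\pi[X]\cap\pi[A]$. Hence
$\pi(\cW)=\pi(\cU)$, a contradiction.
\end{proof}

\section{Interlude: The function $\rho$ and its filter}

We need just two properties of $\rho$, and there is a short construction
of a function which has them.

\begin{lem}[Todorcevic \cite{Tod87}]\label{rho}
There are natural numbers $\rho(\gamma,\delta)$, for
$\gamma<\delta<\w_1$, such that:
\begin{enumerate}
\item For each $\delta$, the map $\gamma\mapsto\rho(\gamma,\delta)$ is
finite-to-one.
\item If $\alpha<\gamma<\delta$ and
$\rho(\alpha,\gamma)\ne\rho(\alpha,\delta)$, then both of these numbers
are at most $\rho(\gamma,\delta)$.
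\end{enumerate}
\end{lem}
\begin{proof}
By recursion on $\delta$, we find finite sets
$F_0(\delta)\sbst F_1(\delta)\sbst\cdots$ with union $\delta$ such that
\begin{equation}\label{coh}
\gamma\in F_n(\delta)\quad\Longrightarrow\quad
F_n(\gamma)=F_n(\delta)\cap\gamma.
\end{equation}
Put $F_n(0)=\emptyset$ and $F_n(\beta+1)=F_n(\beta)\cup\{\beta\}$. For a
limit $\delta$, choose $\delta_0<\delta_1<\cdots$ cofinal in $\delta$ and
$0=n_0<n_1<\cdots$ with $\delta_i\in F_{n_{i+1}}(\delta_{i+1})$. Put
$$F_n(\delta)=F_n(\delta_i)\cup\{\delta_i\}
\quad\mbox{for } n\in[n_i,n_{i+1}).$$
Every set of the form $F_n(\beta)\cup\{\beta\}$ inherits \eqref{coh}.
In the limit case, the sets $F_n(\delta)$ increase with $n$ because
$F_{n_{i+1}}(\delta_i)\cup\{\delta_i\}\sbst F_{n_{i+1}}(\delta_{i+1})$.
Their union contains each $\delta_i$, so by \eqref{coh} it is $\delta$.

Let $\rho(\gamma,\delta)=\min\{n : \gamma\in F_n(\delta)\}$. Then (1) is
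clear. If $\alpha<\gamma<\delta$ and $n\ge\rho(\gamma,\delta)$, then by
\eqref{coh}, $\rho(\alpha,\gamma)\le n$ if and only if
$\rho(\alpha,\delta)\le n$. This gives (2).
\end{proof}

\begin{defn}
Fix $\rho$ as in Lemma~\ref{rho}. For $Y\sbst\w_1$ let
$$\rho[Y]=\{\rho(\gamma,\delta) : \gamma,\delta\in Y,\ \gamma<\delta\}.$$
A set $X\sbst\w$ belongs to $\cF_\rho$ if $\w_1$ is a union of countably
many sets $Y$ with $\rho[Y]\as X$.
\end{defn}

\begin{lem}
$\cF_\rho$ is a filter.
\end{lem}
\begin{proof}
It contains the cofinite sets and is closed under supersets. Two countable
covers of $\w_1$ have a countable common refinement, so it is closed
under finite intersections. Every countable cover of $\w_1$ has an
uncountable member $Y$. Some element of $Y$ has infinitely many
predecessors in $Y$, so $\rho[Y]$ is infinite by Lemma~\ref{rho}(1). Thus
all members of $\cF_\rho$ are infinite.
\end{proof}

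\section{Separating a $P_{\aleph_2}$-point from $\cF_\rho$}\label{sep}

Throughout this section, $g\in\ww$ is finite-to-one, and $\cV$ is an
ultrafilter none of whose finite-to-one images is a Q-point. Put
$$e(\gamma,\delta)=g(\rho(\gamma,\delta))\qquad(\gamma<\delta<\w_1).$$
For each $\delta$, the map $\gamma\mapsto e(\gamma,\delta)$ is
finite-to-one.

We will attach to each $\gamma<\w_1$ and each $j\in\w$ three natural
numbers
$$j<a_\gamma(j)<m_\gamma(j)<b_\gamma(j).$$

\begin{notn}
For $\gamma<\delta$, we write $a_{\gamma\delta}$, $m_{\gamma\delta}$ and
$b_{\gamma\delta}$ for the values of $a_\gamma$, $m_\gamma$ and
$b_\gamma$ at $e(\gamma,\delta)$, and let
$$I_{\gamma\delta}=\{k\in\w : a_{\gamma\delta}<k<b_{\gamma\delta}\},
\qquad
C_\delta=\w\sm\bigcup_{\gamma<\delta}I_{\gamma\delta}.$$
\end{notn}

Thus $\delta$ selects one interval from each $\gamma<\delta$. Note that
$C_\delta$ depends only on the functions with indices below $\delta$.

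\begin{lem}\label{intervals}
The functions $a_\gamma,m_\gamma,b_\gamma$ can be chosen so that for each
$\gamma<\w_1$:
\begin{enumerate}
\item[(a)] All values of $a_\gamma$, $m_\gamma$ and $b_\gamma$ lie in
$C_\gamma$.
\item[(b)] If $\alpha<\gamma$, $\rho(\alpha,\gamma)\le n$ and $n'\le n$,
then $b_\alpha(g(n'))\le a_\gamma(g(n))$.
\item[(c)] For each $A\in\cV$, the set of all $j$ such that $A$ meets both
$[a_\gamma(j),m_\gamma(j))$ and $[m_\gamma(j),b_\gamma(j))$ is in $\cV$.
\end{enumerate}
Moreover, for all $\alpha<\gamma<\delta<\w_1$:
\begin{enumerate}
\item[(d)] If $\rho(\alpha,\gamma)\ne\rho(\alpha,\delta)$, then
$b_{\alpha\gamma}\le a_{\gamma\delta}$ and
$b_{\alpha\delta}\le a_{\gamma\delta}$.
\item[(e)] None of $a_{\gamma\delta},m_{\gamma\delta},b_{\gamma\delta}$
lies in $I_{\alpha\delta}$.
\end{enumerate}
\end{lem}
\begin{proof}
We first check that (a) and (b) for a given $\gamma$ imply (d) and (e)
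for this $\gamma$ and all $\alpha<\gamma<\delta$. If
$\rho(\alpha,\gamma)\ne\rho(\alpha,\delta)$, then both numbers are at most
$n=\rho(\gamma,\delta)$, by Lemma~\ref{rho}(2). Using each of them as $n'$
in (b) gives (d), and hence (e). If
$\rho(\alpha,\gamma)=\rho(\alpha,\delta)$, then
$I_{\alpha\delta}=I_{\alpha\gamma}$ is disjoint from $C_\gamma$, and (e)
follows from (a).

The construction is by recursion. Assume that the functions are defined,
and satisfy (a)--(c), for all $\gamma<\delta$.

We claim that $C_\delta$ is infinite. It suffices to find, for each
$p\notin C_\delta$, a member of $C_\delta$ above $p$. If
$p\in I_{\gamma\delta}$, then $e(\gamma,\delta)<p$, so there are only
finitely many such $\gamma$. Choose one for which $q=b_{\gamma\delta}$ is
largest. Then $q>p$. Suppose that $q\in I_{\beta\delta}$ for some
$\beta<\delta$. Clearly $\beta\ne\gamma$, and (e) excludes $\beta<\gamma$,
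so $\gamma<\beta$. Since $b_{\beta\delta}>q$, the choice of $\gamma$ gives
$p\notin I_{\beta\delta}$. Therefore
$$a_{\gamma\delta}<p\le a_{\beta\delta}<q=b_{\gamma\delta}.$$
So $a_{\beta\delta}\in I_{\gamma\delta}$, contradicting (e) for
$\gamma<\beta<\delta$. Thus $q\in C_\delta$, and the claim is proved.

Now fix $j$. Finitely many $n$ satisfy $g(n)=j$, and for each of them
finitely many $\alpha<\delta$ satisfy $\rho(\alpha,\delta)\le n$. So (b)
imposes only finitely many lower bounds on $a_\delta(j)$. Choose
$a_\delta(j)\in C_\delta$ above these bounds and above $j$. This defines
$a_\delta$.

Apply Lemma~\ref{long} to $\cV$ and $a_\delta$. The conclusion of that
lemma persists when the function it provides is increased. So we may take
this function to have values in $C_\delta$ and to exceed $a_\delta$
everywhere. Call it $m_\delta$. Obtain $b_\delta$ from $m_\delta$ in the
same way. Then (a)--(c) hold for $\delta$.
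\end{proof}

\begin{defn}
For $\delta<\w_1$, define $c_\delta:\w\to\{0,1\}$ by
$$c_\delta(k)=|\{\gamma<\delta : m_{\gamma\delta}\le k\}|\bmod 2.$$
The set being counted is finite, since $e(\gamma,\delta)<m_{\gamma\delta}$.
\end{defn}

Each of $c_\gamma$ and $c_\delta$ may change its value many times on
$I_{\gamma\delta}$. The point of the construction is that their sum
changes its parity there exactly once.

\begin{lem}\label{parity}
Assume that $\gamma<\delta$ and
$a_{\gamma\delta}\le k<m_{\gamma\delta}\le k'<b_{\gamma\delta}$. Then
$c_\gamma(k)\ne c_\gamma(k')$ or $c_\delta(k)\ne c_\delta(k')$.
\end{lem}
\begin{proof}
Let
$$S=\{\alpha<\gamma : k<m_{\alpha\gamma}\le k'\},\qquad
T=\{\alpha<\delta : k<m_{\alpha\delta}\le k'\}.$$
Modulo $2$, we have $c_\gamma(k')-c_\gamma(k)\equiv|S|$ and
$c_\delta(k')-c_\delta(k)\equiv|T|$. So it suffices to prove that
$T=S\cup\{\gamma\}$.

By assumption, $\gamma\in T$. If $\gamma<\beta<\delta$, then
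$m_{\beta\delta}\notin I_{\gamma\delta}$ by Lemma~\ref{intervals}(e).
Since $(k,k']\sbst I_{\gamma\delta}$, it follows that $\beta\notin T$.

Let $\alpha<\gamma$. If $\rho(\alpha,\gamma)=\rho(\alpha,\delta)$, then
$m_{\alpha\gamma}=m_{\alpha\delta}$, so $\alpha$ is in both of $S,T$ or in
neither. Otherwise, by Lemma~\ref{intervals}(d), both $m_{\alpha\gamma}$
and $m_{\alpha\delta}$ are below $a_{\gamma\delta}\le k$, and $\alpha$ is
in neither.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{filter}]
Let $\cU$ be a $P_{\aleph_2}$-point with no selective finite-to-one image,
and let $g$ be any finite-to-one function. We find $B\in g(\cU)$ with
$\w\sm B\in g(\cF_\rho)$.

The ultrafilter $\cV=g(\cU)$ is a $P_{\aleph_2}$-point. Its finite-to-one
images are P-points and are not selective, so they are not Q-points. Carry
out the construction above for $g$ and $\cV$.

For each $\gamma<\w_1$, choose $A_\gamma\in\cV$ on which $c_\gamma$ is
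constant. Take $A\in\cV$ with $A\as A_\gamma$ for all $\gamma$. By
Lemma~\ref{intervals}(c), each of the sets
$$B_\gamma=\{j : A\mbox{ meets both }[a_\gamma(j),m_\gamma(j))
\mbox{ and }[m_\gamma(j),b_\gamma(j))\}$$
is in $\cV$. Take $B\in\cV$ with $B\as B_\gamma$ for all $\gamma$. Then
$\w_1$ is the union of the sets
$$Y_t=\{\gamma<\w_1 : A\sm t\sbst A_\gamma\mbox{ and }
B\sm t\sbst B_\gamma\}\qquad(t\in\w).$$

Let $\gamma<\delta$ be in $Y_t$, and suppose that $j=e(\gamma,\delta)$ is
in $B\sm t$. Then $j\in B_\gamma$, so there are $k,k'\in A$ with
$$t\le j<a_{\gamma\delta}\le k<m_{\gamma\delta}\le k'<b_{\gamma\delta}.$$
Both $k$ and $k'$ lie in $A\sm t\sbst A_\gamma\cap A_\delta$. Thus
$c_\gamma(k)=c_\gamma(k')$ and $c_\delta(k)=c_\delta(k')$, contradicting
Lemma~\ref{parity}.

We have shown that, for each $t$,
$$\rho[Y_t]\sbst g^{-1}[\w\sm B]\cup\{n : g(n)<t\}.$$
The last set is finite. Hence $g^{-1}[\w\sm B]\in\cF_\rho$, as required.
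\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
Under NCF, a $P_{\aleph_2}$-point would be nearly coherent with
$\cF_\rho$. By Theorem~\ref{filter} it would have a selective image,
contrary to Lemma~\ref{facts}(2).
\end{proof}

\section{Keeping $\fb$ and $\cov(\Dfin)$ small}\label{small}

It remains to obtain a $P_{\aleph_2}$-point from the inequalities
$\aleph_1<\fb$ and $\fu<\fd$. Here a covering number enters.

\begin{defn}
For an infinite cardinal $\theta$, let $\sigma(\theta)$ be the least size
of a family $\cP\sbst[\theta]^{<\fb}$ such that every subset of $\theta$
of size at most $\aleph_1$ is covered by countably many members of $\cP$.
In Shelah's notation, this is
$\operatorname{cov}(\theta,\fb,\aleph_2,\aleph_1)$.
\end{defn}

\begin{lem}\label{cover}
Assume that $\aleph_1<\fb$.
\begin{enumerate}
\item If $\cf(\theta)\ne\w_1$ and $\sigma(\mu)\le\theta$ for all infinite
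cardinals $\mu<\theta$, then $\sigma(\theta)\le\theta$.
\item If $\theta<\fb^{+\w_1}$, then $\sigma(\theta)\le\theta$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) For each ordinal $\alpha<\theta$, take a suitable family of at most
$\theta$ subsets of $\alpha$, and let $\cP$ be the union of these families.
As $\cf(\theta)\ne\w_1$, every subset of $\theta$ of size at most
$\aleph_1$ is a countable union of bounded sets. So $\cP$ is as required.

(2) If $\theta<\fb$, use $\cP=\{\theta\}$. Since $\fb$ is regular and
greater than $\aleph_1$, no cardinal in $[\fb,\fb^{+\w_1})$ has cofinality
$\w_1$. For these cardinals, use (1) and induction.
\end{proof}

\begin{prop}\label{image}
Assume that $\aleph_1<\fb$, and that $\cU$ is an ultrafilter with
$\chi(\cU)<\fd$ and $\sigma(\chi(\cU))<\fd$. Then some finite-to-one image
of $\cU$ is a $P_{\aleph_2}$-point.
\end{prop}
\begin{proof}
Let $\cB$ be a base of $\cU$ of size $\chi(\cU)$, and let
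$\cP\sbst[\cB]^{<\fb}$ witness that $\sigma(\chi(\cU))<\fd$. For each
$P\in\cP$, choose $f_P$ with $A^+\le^*f_P$ for all $A\in P$. By
Lemma~\ref{bounded}, there is $h$ with $f_P\le_\cU h$ for all $P\in\cP$.
Take $\pi$ and $E$ from Lemma~\ref{fold}, and put
$$E_P=\{n\in E : f_P(n)\le h(n)\}\in\cU.$$
Let $A\in P$. For all but finitely many $n\in E_P$ we have
$n<A^+(n)\le h(n)$, and so $\pi(n)=\pi(A^+(n))$. Thus
$\pi[E_P]\as\pi[A]$.

Now let $X_\alpha\in\pi(\cU)$ for $\alpha<\w_1$. Choose $A_\alpha\in\cB$
with $\pi[A_\alpha]\sbst X_\alpha$, and cover
$\{A_\alpha : \alpha<\w_1\}$ by sets $P_i\in\cP$, $i\in\w$. By
Lemma~\ref{facts}(1), $\cU$ is a P-point, so there is $D\in\cU$ with
$D\as E_{P_i}$ for all $i$. Then $\pi[D]\in\pi(\cU)$, and
$\pi[D]\as X_\alpha$ for all $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
By Lemma~\ref{facts}(2), $\fu<\fd$. If $\aleph_1<\fb$ and
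$\fu<\fb^{+\w_1}$, then $\sigma(\fu)\le\fu$ by Lemma~\ref{cover}.
Proposition~\ref{image}, applied to an ultrafilter of character $\fu$,
gives a $P_{\aleph_2}$-point. This contradicts part (1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{upper}]
If $\fd\le\fr$, then $\mcf\le\fd\le\fr$. Assume that $\fr<\fd$. By
Aubrey's inequality $\fr\ge\min\{\fu,\fd\}$ \cite{Aubrey}, we have
$\fu=\fr$. Lemma~\ref{cover} and Proposition~\ref{image} give a
$P_{\aleph_2}$-point $\cU$ of character $\fr$. By Lemma~\ref{facts}(1) and
Theorem~\ref{filter}, $\cU$ is not nearly coherent with $\cF_\rho$. Hence
it is not nearly coherent with any ultrafilter $\cW\supseteq\cF_\rho$, and
$\cof(\ww/\cW)\le\fr$ by Lemma~\ref{cofinal}. The remaining assertions
follow from $\max\{\fb,\fg\}\le\cov(\Dfin)\le\mcf$.
\end{proof}

Theorem~\ref{main} also applies to the principles which are stronger than
NCF. For example, $\fu<\fg$ implies NCF, $\fb=\fu$ and $\fg=\fc$
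\cite{BlassG}. So it implies $\fu=\aleph_1$, and then $\fc=\aleph_2$ by
Shelah's inequality $\fg\le\fb^+$ \cite{ShG}.

We do not know whether NCF implies $\fb=\aleph_1$ with no further
hypothesis, nor whether it implies $\fu=\aleph_1$. Our proofs leave the
following room for a counterexample to the first implication.

\begin{thm}\label{stronger}
Assume NCF and $\aleph_1<\fb$. Then:
\begin{enumerate}
\item $\fb^{+\w_1}\le\fu<\fd\le\sigma(\fu)$.
\item If $0^\#$ does not exist, then $\cf(\fu)=\w_1$ and $\fd=\fu^+$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) follows from Theorem~\ref{main}, Lemma~\ref{facts}(2) and
Proposition~\ref{image}.

(2) By Jensen's covering theorem, for each uncountable cardinal $\mu$,
every subset of $\mu$ of size $\aleph_1$ is contained in a constructible
subset of $\mu$ of size $\aleph_1$. There are at most $\mu^+$
constructible subsets of $\mu$, so $\sigma(\mu)\le\mu^+$. By (1), this
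gives $\fd=\fu^+$. If $\cf(\fu)\ne\w_1$, then $\sigma(\fu)\le\fu$ by
Lemma~\ref{cover}(1), contradicting (1).
\end{proof}

\end{document}
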